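\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{numberlesscorollary}{Corollary}

\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Or}{\operatorname{O}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}^4}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title[A Smale Conjecture for connected sums]
{A Smale Conjecture for connected sums:\\ conformally flat metrics of
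positive scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 57S05; Secondary 57M50, 53C18, 30F40, 58D17}
\maketitle

The $3$-orbifolds that we study are smooth, effective, closed, connected
and orientable, and manifolds are counted among them. \emph{Conformally
flat} means locally conformally flat. Spaces of maps and of metrics carry
the $C^\infty$-topology.

S.~Hong, D.~McCullough and J.~H.~Rubinstein \cite{HMR} proved that
$\Isom(L)\to\Diff(L)$ is a homotopy equivalence for each lens space
$L=L(m,q)$ with $m>2$. The corresponding statement for $S^3$ is the Smale
Conjecture, a theorem of A.~Hatcher \cite{H1}. R.~Bamler and B.~Kleiner
\cite{BK1,BK2} have since proved it for all elliptic $3$-manifolds, and
T.-K.~A.~Chow and Y.~Li \cite{CL} for spherical $3$-orbifolds.

These theorems can be stated without choosing a metric. On an elliptic
manifold $M$, every conformally flat metric is conformal to a round one,
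and the conformally flat metrics of positive scalar curvature form a space
homotopy equivalent to $\Diff(M)/\Isom(M)$. So the Smale Conjecture for $M$
says that this space of metrics is contractible. In that form it makes
sense for a connected sum of lens spaces, and indeed for every $3$-manifold
of positive scalar curvature, since these all carry such metrics. Bamler
and Kleiner asked whether the space is always empty or contractible
\cite[Question~1.8]{BK2}, and pointed out that this would imply their
deformation theorem for families of metrics \cite[Theorem~1.6]{BK2}. The
answer is known to be yes when $\pi_1(M)$ is finite and when
$M=S^2\times S^1$; see J.~Deng \cite{Deng}. We answer the question in full,
and for orbifolds as well.

\begin{theoremA}
For every $3$-orbifold $\cO$, the space of conformally flat metrics of
positive scalar curvature on $\cO$ is empty or contractible. In particular,
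it is contractible for every connected sum of elliptic $3$-manifolds and
copies of $S^2\times S^1$.
\end{theoremA}

The conformal classes of these metrics are those uniformized by convex
cocompact Kleinian groups whose limit sets have Hausdorff dimension less
than $1/2$. Our proof works for any bound up to $1$, which is the largest
bound that forces the limit set to be totally disconnected. Let
$\cK_\alpha(\cO)$ be the space of conformal structures on $\cO$ that are
equivalent to the quotient of the domain of discontinuity of a convex
cocompact subgroup of $\Isom(\HH)$ with limit set of dimension less
than~$\alpha$.

\begin{theoremB}
For every $3$-orbifold $\cO$ and every $0<\alpha\leq 1$, the space
$\cK_\alpha(\cO)$ is empty or contractible.
\end{theoremB}

Like the Smale Conjecture, Theorem~A describes a diffeomorphism group by
finite-dimensional geometry. Suppose that $\cO$ has a conformally flat
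metric of positive scalar curvature. Write $\cO=X/\Gamma$ with $X$ simply
connected, and let $\Diff_\Gamma(X)$ be the centralizer of $\Gamma$ in
$\Diff(X)$. When $\Gamma$ has trivial center, as it does for a nontrivial
connected sum of manifolds, this is the kernel of
$\Diff(\cO)\to\Out(\Gamma)$, a union of components of $\Diff(\cO)$.

\begin{numberlesscorollary}
The holonomy representations of the conformally flat metrics of positive
scalar curvature on $\cO$ form a finite-dimensional manifold $\cR(\cO)$, on
which $\Or(4)$ acts by conjugation, and
\[ B\Diff_\Gamma(X)\simeq E\!\Or(4)\times_{\Or(4)}\cR(\cO)\ . \]
\end{numberlesscorollary}

For a lens space, $\cR(\cO)$ is a single conjugacy class, and the
right-hand side is the classifying space of the centralizer of $\Gamma$ in
$\Or(4)$. We do not give a new proof of that case. The theorems for finite
$\Gamma$ are an ingredient of our argument, and what is new is the passage
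to all infinite $\Gamma$. We do not know what happens for $\alpha>1$.

\section{Outline of the proof}
\label{sec:outline}

Section~\ref{sec:reductions} deduces Theorem~A and the corollary from
Theorem~B. It also reduces Theorem~B to showing that every map
$S^k\to\cK_\alpha(\cO)$ is null-homotopic when $\Gamma$ is infinite and
virtually free. We want to cut each structure of such a family along round
spheres into pieces with finite fundamental group. The difficulty is to
find the spheres, and to find them compatibly at all parameters. There are
three steps.

Step~1 deforms the family until all closed geodesics of the associated
hyperbolic $4$-orbifolds are long. If a hyperplane of $\HH$ misses the
limit set, one can pull its two sides apart, and this does not decrease any
distance. To first order this can be done along many hyperplanes at once,
even when they cross. In section~\ref{sec:flow} we integrate over all
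hyperplanes that miss the limit set by a definite angle, and obtain a flow
on the space of representations. Since the limit set has dimension less
than $1$, such hyperplanes are plentiful. The main point is that they stay
uniformly plentiful along the flow, although the flow leaves every compact
set. This is proved in section~\ref{sec:carriers}.

Pulling apart along a hyperplane is the analogue of W.~Thurston's strip
deformation of a hyperbolic surface \cite{Th}. Its infinitesimal form, and
the use of equivariant vector fields to describe it, come from the work of
J.~Danciger, F.~Gu\'eritaud and F.~Kassel \cite{DGK1,DGK2}. The uniform
estimates use shortest carrier graphs, in the manner of M.~White \cite{Wh}
and J.~Souto \cite{So}. Carrier graphs also appear in a recent preprint of
Y.~Hou \cite{Hou}, according to which a finitely generated, torsion-free,
nonelementary Kleinian group of dimension at most $1/2$ is a classical
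Schottky group. That is a statement about one group at a time, and we do
not use it.

Step~2, in section~\ref{sec:necks}, finds the spheres. Once all geodesics
are long, the conformal structure has enough long necks to cut it into
pieces with finite fundamental group. The necks are canonical and disjoint,
so the choices made at different parameters do not interfere.

Step~3 contracts the family. In section~\ref{sec:standard}, the Smale
Conjecture for the pieces shows that the structures that are standard along
a fixed system of spheres form a weakly contractible space. These
structures are conformal connected sums in the sense of R.~Kulkarni
\cite{Kul}. In section~\ref{sec:complex} we show that the systems
themselves form a contractible complex. This is a version of Hatcher's
surgery argument \cite{H2}; a similar space of sphere systems is used by
R.~Boyd, C.~Bregman and J.~Steinebrunner \cite{BBS} to study $B\Diff(M)$.
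Section~\ref{sec:end} combines the three steps.

\section{Reductions}
\label{sec:reductions}

Let $G=\Isom(\HH)$, which is also the group of conformal transformations of
$S^3$, and let $o\in\HH$ be the point fixed by $\Or(4)$. A \emph{structure}
on $\cO$ is a conformal class of conformally flat metrics. We topologize
the structures by representing each one by its metric with a fixed volume
form.

We may assume that $\cO$ has a structure. Then $\cO$ is developable, so
$\cO=X/\Gamma$, where $X$ is a simply connected manifold on which $\Gamma$
acts effectively, properly and cocompactly. Objects on $\cO$ are regarded
as $\Gamma$-invariant objects on $X$. A structure $c$ has a developing map
$\varphi\colon X\to S^3$ and a holonomy $\rho\colon\Gamma\to G$, and $G$
acts simply transitively on the pairs $(\varphi,\rho)$ belonging to $c$.
Normalizing the $2$-jet of $\varphi$ at a point gives a pair that depends
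continuously on~$c$.

We will use two standard facts several times. The first is that the
homomorphisms from a finite group to a Lie group that lie near a given one
are conjugate to it, by elements that can be chosen continuously. The
second is the isotopy extension theorem \cite{P1} in equivariant form. Let
$N$ be an invariant cocompact submanifold of codimension $0$. An
equivariant embedding of $N$ close to the inclusion extends to an
equivariant diffeomorphism supported in a prescribed invariant neighborhood
of $N$. The extension depends continuously on the embedding, and is the
identity for the inclusion. (Write the embedding as the exponential of a
vector field for an invariant metric, then extend, average and cut off the
field.)

\subsection{Finite groups}
The next theorem is \cite[Corollary~1.1]{CL}. For free actions it follows
from the Smale Conjecture for elliptic manifolds \cite{H1,HMR,BK1,BK2}, by
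lifting to $S^3$ and keeping the components that centralize the deck group.
When $\cO$ is a manifold, only free actions will occur.

\begin{theorem}
For a finite subgroup $\Phi$ of $\SO(4)$, the inclusion of the centralizer
of $\Phi$ in $\Or(4)$ into $\Diff_\Phi(S^3)$ is a homotopy equivalence.
\label{thm:smale}
\end{theorem}

Orientability of $\cO$ is needed only in order to quote this statement. Its
version for finite subgroups of $\Or(4)$ gives our results for
nonorientable orbifolds, with the same proofs.

\begin{lemma}
Let $\Phi\subset\SO(4)$ be finite, let $G_\Phi$ be its centralizer in $G$,
and let $\cC_\Phi$ be the space of $\Phi$-invariant structures on $S^3$.
Pulling back the round structure defines a principal $G_\Phi$-bundle
$\Diff_\Phi(S^3)\to\cC_\Phi$, and $\cC_\Phi$ is weakly contractible.
\label{lem:finite}
\end{lemma}

\begin{proof}
The developing map of a structure on $S^3$ is a diffeomorphism \cite{Kui}.
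If the structure is $\Phi$-invariant, the holonomy of $\Phi$ fixes a point
of $\HH$, so we may take it to be orthogonal. By de Rham's theorem
\cite{dR}, smoothly conjugate orthogonal actions of a finite group on a
sphere are orthogonally conjugate. So we may take the developing map to lie
in $\Diff_\Phi(S^3)$, and it is then unique up to $G_\Phi$. The first
standard fact provides local sections. Polar decomposition retracts
$G_\Phi$ onto the centralizer of $\Phi$ in $\Or(4)$, so the last assertion
follows from theorem~\ref{thm:smale}.
\end{proof}

\subsection{Positive scalar curvature}
A representation $\rho\colon\Gamma\to G$ is \emph{convex cocompact} if
$\gamma\mapsto\rho(\gamma)o$ is a quasi-isometric embedding. We write
$\Lambda_\rho$ for its limit set, $\Omega_\rho$ for $S^3-\Lambda_\rho$, and
$\CH_\rho$ for the convex hull of $\Lambda_\rho$ in $\HH$. The exponential
growth rate of its orbits is denoted by $\delta(\rho)$. It equals the
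Hausdorff dimension of $\Lambda_\rho$ \cite{Su1}, and is $0$ for finite
$\Gamma$.

Call a structure $c$ \emph{Kleinian} if $\rho$ is convex cocompact and
$\varphi$ is a diffeomorphism onto $\Omega_\rho$, and then put
$\delta(c)=\delta(\rho)$. A compact subset of $S^3$ of dimension less than
$1$ has connected and simply connected complement. So for $\alpha\leq1$,
the space $\cK_\alpha=\cK_\alpha(\cO)$ consists of the Kleinian structures
with $\delta(c)<\alpha$.

\begin{proposition}
Passing to the conformal class is a homotopy equivalence from the space of
conformally flat metrics of positive scalar curvature on $\cO$
to~$\cK_{1/2}$.
\label{prop:psc}
\end{proposition}

\begin{proof}
A structure on a closed $3$-manifold contains a metric of positive scalar
curvature if and only if it is Kleinian with $\delta<1/2$. Here the
injectivity of the developing map is from \cite{SY,AA}, the criterion in
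terms of $\delta$ is from \cite{SY,Na}, and convex cocompactness is from
\cite{Iz}.

The same holds for orbifolds. Under either condition $\varphi$ is
injective, because a conformal map to $S^3$ from a complete $3$-manifold of
nonnegative scalar curvature is injective \cite[Corollary~4]{ChL}. So
$\rho$ is faithful, and by Selberg's lemma a manifold covers $\cO$ finitely
and regularly. Neither condition is affected by passing to this cover. For
scalar curvature, the reason is that the positive first eigenfunction of
the conformal Laplacian is invariant under isometries.

If $g$ represents $c$, then $w^4g$ has positive scalar curvature when $w>0$
and $-8\Delta_gw+R_gw>0$. These conditions are open in $(g,w)$ and convex
in $w$. A partition of unity gives a section over $\cK_{1/2}$, and linear
interpolation in $w$ retracts the space of metrics onto it.
\end{proof}

So Theorem~A follows from Theorem~B. From now on we fix $\alpha\leq1$ and
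assume that $\cK_\alpha$ is nonempty.

\subsection{Holonomy}
The group $\Gamma$ is word-hyperbolic with totally disconnected boundary,
so it has a free subgroup $F$ of finite index \cite{GH}. Let $n$ be the
rank of $F$. The second cohomology of $\Gamma$ vanishes with coefficients
in any real representation. Therefore $\Hom(\Gamma,G)$ is a smooth
manifold, and its tangent space at $\rho$ is the space of cocycles with
values in the Killing fields of~$\HH$.

We recall the stability properties of convex cocompact representations (see
\cite{Su2,GW}). They form an open subset $\cR$ of $\Hom(\Gamma,G)$, and the
following hold.
\begin{enumerate}
\item[(S1)] The equivariant homeomorphism $\partial\Gamma\to\Lambda_\rho$
depends continuously on $\rho\in\cR$, in the uniform topology. Hence
$\CH_\rho$ varies continuously too.
\item[(S2)] The group $\Gamma$ acts properly on
$\{(\rho,z)\mid\rho\in\cR,\ z\in\Omega_\rho\}$, and the quotient maps
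properly to $\cR$.
\item[(S3)] Given $\rho_1\in\cR$ and $\epsilon>0$, there is a constant $C$
such that $d(o,\rho(\gamma)o)\geq(1-\epsilon)\,d(o,\rho_1(\gamma)o)-C$ for
all $\gamma$ and all $\rho$ near~$\rho_1$.
\end{enumerate}
For (S3), follow the segment from $o$ to $\rho_1(\gamma)o$ by a broken
geodesic through orbit points at a large, roughly constant spacing. For
$\rho$ near $\rho_1$, each length changes by at most $1$, and the Gromov
products at the corners stay bounded independently of the spacing.

By (S3), the set $\cR_\alpha=\{\rho\in\cR\mid\delta(\rho)<\alpha\}$ is
open. Let $\cD_\alpha\approx G\times\cK_\alpha$ be the space of pairs
$(\varphi,\rho)$ belonging to structures in $\cK_\alpha$.

\begin{lemma}
The holonomy map $\cD_\alpha\to\cR_\alpha$ is a principal
$\Diff_\Gamma(X)$-bundle over a union of components of $\cR_\alpha$.
\label{lem:holonomy}
\end{lemma}

\begin{proof}
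By (S2), vector fields on $\cR$ have $\Gamma$-invariant lifts to the set of
pairs $(\rho,z)$, and the lifts can be integrated as in Ehresmann's
theorem. For $\rho$ near $\rho_1$, this gives a smooth family of
equivariant diffeomorphisms $h_\rho\colon\Omega_{\rho_1}\to\Omega_\rho$.
The map $(\varphi,\rho)\mapsto(h_\rho^{-1}\varphi,\rho)$ is a local
trivialization.
\end{proof}

Granting Theorem~B, the space $E\!\Or(4)\times_{\Or(4)}\cD_{1/2}$ is
contractible, since $G/\Or(4)=\HH$. By the lemma, it is a principal
$\Diff_\Gamma(X)$-bundle over $E\!\Or(4)\times_{\Or(4)}\cR(\cO)$, and
$\cR(\cO)$ is open in $\Hom(\Gamma,G)$. This proves the corollary.

The lemma also shows that $\cD_\alpha$ is a metrizable Fr\'echet manifold.
Its retract $\cK_\alpha$ therefore has the homotopy type of a CW-complex
\cite{P2}, and it suffices to prove that every map $S^k\to\cK_\alpha$ is
null-homotopic. For finite $\Gamma$, this is lemma~\ref{lem:finite}.
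\emph{From now on, $\Gamma$ is infinite.}

\section{Carrier graphs and gaps in the limit set}
\label{sec:carriers}

In this section and the next, we assume that $n\geq2$ and fix a compact set
$A\subset\cR_\alpha$. Let $\widehat A$ be the set of
$\rho\in\Hom(\Gamma,G)$ for which there exist $\rho_0\in A$ and a
$1$-Lipschitz map $\psi\colon\HH\to\HH$ with
\[ \psi(o)=o\qquad\text{and}\qquad
\psi\circ\rho(\gamma)=\rho_0(\gamma)\circ\psi
\quad\text{for all }\gamma\in\Gamma\ . \]
Then $d(o,\rho(\gamma)o)\geq d(o,\rho_0(\gamma)o)$, so
$\widehat A\subset\cR_\alpha$. By the Arzel\`a--Ascoli theorem,
$\widehat A$ is closed in $\Hom(\Gamma,G)$. We will obtain estimates that
are \emph{uniform,} meaning that their constants do not depend on
$\rho\in\widehat A$. The letter $C$ stands for various uniform constants,
$|\gamma|$ is word length in a fixed basis of $F$, and $\ell_\rho(\gamma)$
is the translation length of $\rho(\gamma)$.

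We use freely the Morse lemma on quasigeodesics, and the fact that the
convex hull of a closed subset of $S^3$ lies within a universal distance of
the union of the geodesics with both ends in that set.

\begin{lemma}
There are uniform constants $a>0$ and $0<s<1$ such that the following hold
for all $\rho\in\widehat A$ and $x,y\in\HH$.
\begin{enumerate}
\item For some $g\in F$, we have
$d(x,\rho(\gamma)x)\geq a\,|g^{-1}\gamma g|$ for all $\gamma\in F$. In
particular, $\ell_\rho(\gamma)\geq a$ for all $\gamma\neq1$ in $F$.
\item For each $R\geq0$, at most $Ce^{sR}$ elements $\gamma\in F$ satisfy
$d(x,\rho(\gamma)y)\leq R$.
\end{enumerate}
\label{lem:orbits}
\end{lemma}

\begin{proof}
Applying $\psi$, we may assume that $\rho\in A$. Applying the nearest point
projection, which is equivariant and $1$-Lipschitz, we may assume that
$x,y\in\CH_\rho$. By (S3) and compactness, the orbit maps of the $\rho\in A$
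are uniform quasi-isometric embeddings, and (2) holds for $x=y=o$. Hence
$\CH_\rho$ lies within a uniform distance of $\rho(F)o$. This gives (2) in
general. It also gives $d(x,\rho(\gamma)x)\geq a'|g^{-1}\gamma g|-C$ with
$a'>0$ uniform, where $\rho(g)o$ is an orbit point near $x$. Taking powers,
we find that $\ell_\rho(\gamma)\geq a'$ for $\gamma\neq1$. So the additive
constant can be absorbed by decreasing~$a'$.
\end{proof}

A \emph{carrier graph} for $\rho$ is a finite graph $Q$ with a piecewise
geodesic homotopy equivalence $Q\to\HH/\rho(F)$. For each
$\rho\in\widehat A$, choose one whose length is within $1$ of the infimum.
After pruning, straightening, and collapsing edges of length zero, we may
assume that all vertices have valence at least $3$ and all edges are
nonconstant geodesics. Then $Q$ has at most $2n-2$ vertices and $3n-3$
edges. Let $T$ be its universal cover, with the induced path metric $d_T$,
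and let $f\colon T\to\HH$ be the $F$-equivariant lift. It has the following
exchange property.
\begin{enumerate}
\item[($*$)] Let $x,y\in T$, and let $I\subset[x,y]$ be an open arc in an
edge. If no other $F$-translate of $I$ meets $[x,y]$, then $I$ has length
at most $d(fx,fy)+1$.
\end{enumerate}
To see this, attach to $Q$ a new edge joining the images of $x$ and $y$,
mapped by the geodesic $[fx,fy]$. Attach a $2$-cell along the loop formed
by this edge and the image of $[x,y]$. The map extends over the cell. The
resulting complex collapses to $Q$ across the new edge, and to another
graph across $I$. That graph is a carrier graph, and comparing lengths
gives~($*$).

\begin{lemma}
There is a uniform $\lambda\geq1$ such that
$d(fx,fy)\geq\lambda^{-1}d_T(x,y)-\lambda$ for all $x,y\in T$.
\label{lem:tree}
\end{lemma}

\begin{proof}
It suffices to show that every sequence $\rho_i$ in $\widehat A$ has a
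subsequence for which one $\lambda$ works. Pass to a subsequence for which
there are numbers $B$ and $L_i\to\infty$, with $L_i>B$, such that each edge
of the $i$-th graph either has length at most $B$ or has length at least
$L_i$. Call edges of the second kind \emph{long.} In this proof, uniform
means independent of $i$, and we drop $i$ from the notation where we can. A
\emph{cluster} is a component of the complement in $T$ of the interiors of
the long edges.

First, $f$ is a uniform quasi-isometric embedding on each cluster $Y$. Fix
a vertex $y_0\in Y$. Its orbit under the stabilizer $F_Y$ is uniformly
dense in $Y$, and $F_Y$ has a basis of at most $n$ elements, each moving
$y_0$ a uniformly bounded distance. Take $g$ as in
lemma~\ref{lem:orbits}(1) for the point $fy_0$. Conjugation by $g$ carries
the basis into a fixed finite subset of $F$. Finitely generated subgroups
of $F$ are undistorted, and only finitely many conjugated bases occur. So
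for $\gamma\in F_Y$,
\[ d_T(y_0,\gamma y_0)\leq C\,|g^{-1}\gamma g|
\leq Ca^{-1}\,d(fy_0,f\gamma y_0)\ , \]
which proves the assertion.

Next, let $Y^+$ be the union of $Y$ with the adjacent halves of long edges.
We claim that $f$ is a uniform quasi-isometric embedding on $Y^+$. For
$x\in Y^+$, let $\bar x$ be the nearest point of $Y$ and put
$h(x)=d_T(x,\bar x)$. Take $x,y\in Y^+$ with $h(x)\geq h(y)$, and put
$p=d(fx,fy)$. We may assume that $h(x)>0$ and that $y$ is not in the
half-edge $e$ containing $x$. Since $d(f\bar x,f\bar y)\leq p+2h(x)$, it is
enough to prove that $h(x)\leq2p+C$.

If $h(y)=0$, or if $y$ lies in no translate of $e$, then ($*$) applies to
the arc $(\bar x,x)$ and gives $h(x)\leq p+1$. Otherwise $y=\gamma y'$,
where $y'\in(\bar x,x]$ and $1\neq\gamma\in F_Y$. Now ($*$) applies to the
arc $(y',x)$ of $[x,y]$, so $h(x)-h(y)\leq p+1$. Hence $\rho(\gamma)$ moves
$fy'$ a distance at most $2p+1$. If $t$ is the distance from $fy'$ to the
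axis of $\rho(\gamma)$, then
\[ \sinh(p+1/2)\geq\cosh t\,\sinh(\ell_\rho(\gamma)/2)
\geq\cosh t\,\sinh(a/2)\ , \]
so $t\leq p+C$. The axis of $\gamma$ in $T$ lies in $Y$, so by the Morse
lemma the axis of $\rho(\gamma)$ is uniformly close to $f(Y)$. Thus
$d(fy',fz)\leq p+C$ for some $z\in Y$. Applying ($*$) to the arc
$(\bar x,y')$ of $[y',z]$ gives $h(y)\leq p+C$, and the claim follows.

An arc in $T$ of length less than $L_i/2$ lies in a long edge or in some
$Y^+$. So $f$ takes geodesics to local quasigeodesics, with uniform
constants, on a scale that tends to infinity. By the local-to-global
principle \cite[Chapter~3]{CDP}, these are uniform quasigeodesics for all
large~$i$.
\end{proof}

Consequently, $f$ identifies the ends of $T$ with $\Lambda_\rho$, and there
is a uniform $D$ with the following two properties. The image of any arc
$[x,y]$ lies within $D$ of $[fx,fy]$. The convex hull of the ends of any
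subtree $T'$ lies within $D$ of $f(T')$.

For a unit tangent vector $v$ of $\HH$, let $b(v)$ be its base point and
$H_v$ the hyperplane through $b(v)$ perpendicular to $v$. Let
$\theta_\rho(v)\in[0,\pi/2]$ be the least angle between $H_v$ and a ray
from $b(v)$ to $\Lambda_\rho$. We recall the formula for the angle of
parallelism. If $\xi\in S^3$ projects orthogonally to the point at signed
distance $t$ along the geodesic tangent to $v$, then the angle between $v$
and the ray to $\xi$ has cosine $\tanh t$.

\begin{proposition}
There is a uniform $r>0$ such that, for every $\rho\in\widehat A$, each
geodesic segment of length $1$ in $\CH_\rho$ has a unit tangent vector $v$
with $\theta_\rho(v)\geq2r$.
\label{prop:gaps}
\end{proposition}

\begin{proof}
Let $x$ be the initial point of the segment, and let $R>0$. Let $T_R$ be
the smallest connected subset of $T$ containing $f^{-1}(B(x,R+D))$, where
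balls are closed. Its image lies in $B(x,R+2D)$, so by
lemma~\ref{lem:orbits}(2) it contains at most $Ce^{sR}$ vertices. As it is
connected and valences are bounded, it meets at most $Ce^{sR}$ edges. The
image of each edge meets $B(x,R+D)$ in a segment of length at most
$2(R+D)$. So $\CH_\rho\cap B(x,R)$ is covered by $C(R+1)e^{sR}$ balls of
radius $D+1$.

The rays from $x$ to $\Lambda_\rho$ lie in $\CH_\rho$. Considering their
points at distance $R$ from $x$, we see that in the visual metric at $x$,
the set $\Lambda_\rho$ is covered by at most $C(R+1)e^{sR}$ sets of
diameter at most $Ce^{-R}$. Since $s<1$, we can fix a uniform $R$ for which
the sum of the diameters is less than $\frac12\tanh1$. Let $q$ be the
resulting uniform bound on the number of sets.

Let $t(\xi)$ be the signed distance from $x$ to the projection of $\xi$ on
the line containing our segment. The function $\tanh t(\xi)$ is
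$1$-Lipschitz in the visual metric. Its values on $\Lambda_\rho$ therefore
lie in $q$ intervals of total length less than $\frac12\tanh1$, and they
miss an open subinterval of $[0,\tanh1]$ of length $(\tanh1)/(2q+2)$. So
$t(\Lambda_\rho)$ misses an open subinterval of $[0,1]$ at least that long.
The tangent vector $v$ at its midpoint satisfies
$\sin\theta_\rho(v)\geq\tanh\bigl((\tanh1)/(4q+4)\bigr)$.
\end{proof}

We need one more fact about these hyperplanes. Let $\pi$ denote the nearest
point projection to $\CH_\rho$. It extends continuously to $\Omega_\rho$.

\begin{lemma}
For each $\theta>0$ there is a number $R(\theta)$ such that, for any
$\rho\in\cR$, if $d(b(v),\CH_\rho)\leq2$ and $\theta_\rho(v)\geq\theta$,
then $\pi(H_v)\subset B(b(v),R(\theta))$.
\label{lem:projection}
\end{lemma}

\begin{proof}
Put $b=b(v)$, and let $Z$ be the union of the rays from $b$ to
$\Lambda_\rho$. Since triangles are thin, $\CH_\rho$ lies within a
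universal distance of $Z$. For $y\in H_v$, the triangle with vertices $y$,
$\pi(y)$ and $\pi(b)$ has an angle of at least $90^\circ$ at $\pi(y)$. So
$\pi(y)$ is within a universal distance of $[y,\pi(b)]$, and hence of
$[y,b]\subset H_v$. Thus $\pi(y)$ is universally close to both $H_v$ and
$Z$. But every $z\in Z$ satisfies
$\sinh d(z,H_v)\geq\sin\theta\,\sinh d(z,b)$.
\end{proof}

\section{Lengthening all geodesics}
\label{sec:flow}

We keep the notation of section~\ref{sec:carriers}, and carry out Step~1.

\begin{theorem}
There are a number $\nu>0$ and a continuous map
$A\times[0,\infty)\to\widehat A$, written $(\rho_0,t)\mapsto\rho_t$ and
equal to the inclusion at $t=0$, such that
$\ell_{\rho_t}(\gamma)\geq e^{\nu t}\ell_{\rho_0}(\gamma)$ for all
$\gamma\in F$.
\label{thm:flow}
\end{theorem}

\begin{proof}
By (S3), $\Gamma$ acts properly on $\cR\times T^1\HH$ by
$\gamma(\rho,v)=(\rho,\rho(\gamma)v)$. By (S1), the invariant functions
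$d(b(v),\CH_\rho)$ and $\theta_\rho(v)$ are continuous. With $r$ as in
proposition~\ref{prop:gaps}, choose a smooth invariant function $m(\rho,v)$
with values in $[0,1]$ such that
\begin{enumerate}
\item[(i)] $m=1$ where $d(b(v),\CH_\rho)\leq1$ and $\theta_\rho(v)\geq r$,
and
\item[(ii)] $m=0$ unless $d(b(v),\CH_\rho)\leq2$ and
$\theta_\rho(v)\geq r/2$.
\end{enumerate}

Let $\chi_v$ be the characteristic function of the open half-space bounded
by $H_v$ into which $v$ points. Let $\kappa_v$ be the Killing field that
generates translation, without rotation, along the geodesic tangent to $v$,
and has value $v$ at $b(v)$. For a fixed base point it depends linearly on
$v$. At each point of $H_v$, it is perpendicular to $H_v$ and points into
that half-space. Using the Liouville measure, define a vector field on
$\HH$ by
\[ V_\rho(x)=\int_{T^1\HH}\bigl(\chi_v(x)-\chi_v(o)\bigr)\,
\kappa_v(x)\,m(\rho,v)\,dv\ . \]

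If the integrand is nonzero, then $H_v$ meets $[o,x]$, so by
lemma~\ref{lem:projection} the point $b(v)$ lies within $R(r/2)$ of
$\pi([o,x])$. Locally in $(\rho,x)$, then, the integral is taken over a
fixed compact set. In the hyperboloid model, $\chi_v(x)=1$ means that
$\langle v,x\rangle>0$, and the derivative of $\langle v,x\rangle$ along
the geodesic flow is $\langle b(v),x\rangle\neq0$. So this region of
$T^1\HH$ has a smooth boundary that moves smoothly with $x$, and
$V_\rho(x)$ is smooth in $(\rho,x)$. Note that $V_\rho(o)=0$.

By invariance of $m$,
\[ z_\rho(\gamma):=V_\rho-\rho(\gamma)_*V_\rho
=\int\bigl(\chi_v(\rho(\gamma)o)-\chi_v(o)\bigr)\,\kappa_v\,m(\rho,v)\,dv\ . \]
The integral shows that $z_\rho(\gamma)$ is a Killing field, and the first
expression shows that $z_\rho$ is a cocycle. So $z$ is a smooth vector
field on $\cR$. Let $\rho_t$ be its integral curve starting at
$\rho_0\in A$, so that
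$\dot\rho_t(\gamma)\rho_t(\gamma)^{-1}=z_{\rho_t}(\gamma)$. By a
\emph{trajectory} we mean a solution of $\dot x=V_{\rho_t}(x)$. The
definition of $z$ shows that if $x(t)$ is a trajectory, then so is
$\rho_t(\gamma)x(t)$.

For $x\neq y$, let $\mathbf e$ be the unit tangent field of the geodesic
from $x$ to $y$. A Killing field has constant inner product with
$\mathbf e$. So the rate at which $V_\rho$ changes the distance from $x$ to
$y$ is
\[ E_\rho(x,y)=\int\bigl(\chi_v(y)-\chi_v(x)\bigr)\,
\langle\kappa_v,\mathbf e\rangle\,m(\rho,v)\,dv\ . \]
Evaluating the inner product where the geodesic crosses $H_v$, we see that
the integrand is nonnegative. We claim that there is a uniform $\nu>0$ for
which
\begin{align}
0\leq E_\rho(x,y)&\leq C\,(d(x,y)+1)
&&\text{for all $\rho$, $x$ and $y$,}\label{eq:upper}\\
E_\rho(x,y)&\geq\nu\,(d(x,y)-3)
&&\text{for $\rho\in\widehat A$ and $x,y\in\CH_\rho$.}\label{eq:lower}
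\end{align}

For \eqref{eq:upper}, fix a base point $b\neq x,y$, and let $w$ be the unit
vector at $b$ pointing toward $x$. The $v$ at $b$ with $\chi_v(x)=1$ form
the hemisphere centered at $w$. By linearity, the integral of $\kappa_v$
over this hemisphere is $C_0\kappa_w$, for a universal $C_0$. Since $x$
lies on the axis of $\kappa_w$, this field has length $C_0$ at $x$. The
same applies to $y$. As the integrand is nonnegative and $m\leq1$, the
vectors based at $b$ contribute at most $2C_0$ to $E_\rho(x,y)$. By
lemma~\ref{lem:projection}, the base points that contribute lie within
$R(r/2)$ of the path $\pi([x,y])$, whose length is at most $d(x,y)$. They
form a set of volume at most $C(d(x,y)+1)$.

For \eqref{eq:lower}, choose at least $(d(x,y)-3)/2$ unit subsegments of
$[x,y]$, at distance at least $1$ from one another and from $x$ and $y$. By
proposition~\ref{prop:gaps}, each contains a point at which
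$\theta_\rho(\mathbf e)\geq2r$. The function $\theta_\rho$ has a modulus of
continuity independent of $\rho$. So around each of these vectors there is
a ball in $T^1\HH$, of a small radius depending only on $r$, on which
$m=1$, $\chi_v(y)-\chi_v(x)=1$, and
$\langle\kappa_v,\mathbf e\rangle\geq1/2$. The balls are disjoint and have
equal volumes, which proves \eqref{eq:lower}.

Suppose that $\rho_t$ is defined on $[0,t_1]$. Since $E\geq0$, the distance
between two trajectories does not increase as time runs backward. One
trajectory is constant at $o$, so all trajectories can be followed back
from time $t_1$ to time $0$. This defines a $1$-Lipschitz map that fixes
$o$ and intertwines $\rho_{t_1}$ with $\rho_0$. Hence
$\rho_{t_1}\in\widehat A$.

By \eqref{eq:upper}, applied to the trajectories $o$ and $\rho_t(\gamma)o$,
their distance grows at most exponentially. So on bounded time intervals,
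$\rho_t$ stays in a compact subset of $\Hom(\Gamma,G)$. As $\widehat A$ is
closed in $\Hom(\Gamma,G)$ and contained in $\cR$, it follows that $\rho_t$
is defined for all $t\geq0$. It depends continuously on $(\rho_0,t)$.

Finally, let $1\neq\gamma\in F$. The function
$\ell(t)=\ell_{\rho_t}(\gamma)$ is smooth, being the logarithm of a simple
eigenvalue. Take a trajectory $x(t)$ that lies on the axis of
$\rho_t(\gamma)$ at time $t_1$. Then
$d(x(t),\rho_t(\gamma)x(t))\geq\ell(t)$, with equality at $t_1$, so the two
sides have the same derivative there. By \eqref{eq:lower},
$\dot\ell\geq\nu(\ell-3)$. Applying this to high powers of $\gamma$ gives
$\dot\ell\geq\nu\ell$.
\end{proof}

\section{From long geodesics to round spheres}
\label{sec:necks}

Suppose for now that $n\geq2$, so that $\Lambda_\rho$ is a Cantor set. Let
$w_0$ be a large universal constant, to be fixed in the proof of
lemma~\ref{lem:shells}. A \emph{neck} of $\rho\in\cR$ is a partition of
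$\Lambda_\rho$ into two nonempty compact \emph{parts} whose convex hulls
are at distance greater than $w_0$. There is a unique shortest segment
between the two hulls. We call its midpoint the \emph{center} of the neck,
and the line containing it the \emph{axis.}

The complement in $S^3$ of the ends of the axis is conformally the product
$S^2\times\R$ of the unit sphere and a line. The second coordinate is
orthogonal projection to the axis, with the center at $0$. The
\emph{shell} of the neck is $S^2\times[-1,1]$, with its product metric. We
say that $\rho$ has \emph{enough necks} if each point of $\Lambda_\rho$
lies in parts of necks of arbitrarily small diameter.

\begin{lemma}
The shells of the necks of $\rho$ lie in $\Omega_\rho$, are disjoint and
locally finite there, and fall into finitely many $\Gamma$-orbits. If
$\rho$ has enough necks and one sphere $S^2\times\{t\}$ is removed from
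each shell, then each remaining component of $\Omega_\rho$ has compact
closure in $\Omega_\rho$.
\label{lem:shells}
\end{lemma}

\begin{proof}
Consider a neck with center $p$. The two parts project to the axis at
distance at least $w_0/2$ from $p$, on opposite sides. So for large $w_0$,
each unit tangent vector $v$ to the axis based within $1$ of $p$ has
$b(v)\in\CH_\rho$ and $\theta_\rho(v)\geq1$. By lemma~\ref{lem:projection},
$\pi$ carries all these $H_v$, and hence the shell, into $B(p,R_0)$, where
$R_0=R(1)+1$.

Fix $w_0$ so large that, in addition, the two parts are at visual distance
greater than $1$ from each other as seen from $p$, and each has visual
diameter less than $1$ as seen from any point of $B(p,2R_0+1)$. Suppose
that a second neck has its center within $2R_0+1$ of $p$. Each of its parts
has visual diameter less than $1$ from $p$, so lies in a part of the first
neck, and the necks are equal. Thus the centers of distinct necks are more
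than $2R_0+1$ apart. This gives disjointness and local finiteness. The
centers lie in $\CH_\rho$, on which $\Gamma$ acts cocompactly, so there are
finitely many orbits.

Now let $\xi\in\Lambda_\rho$ lie in parts whose diameters tend to $0$. The
centers of these necks leave every compact set. So do the hyperplanes
spanned by the removed spheres, and hence the diameters of those spheres
tend to $0$. The other parts have diameters bounded below, so $\xi$
eventually lies on the small side. Therefore $\xi$ is not in the closure of
any remaining component.
\end{proof}

\begin{lemma}
In the setting of section~\ref{sec:carriers}, there is a uniform $L$ such
that $\rho\in\widehat A$ has enough necks whenever
$\ell_\rho(\gamma)\geq L$ for all $\gamma\neq1$ in~$F$.
\label{lem:enough}
\end{lemma}

\begin{proof}
The edges of $Q$ of length less than $L'=L/(3n-3)$ form a forest. So each
ray in $T$ crosses infinitely many edges of length at least $L'$. Removing
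the interior of such an edge leaves two subtrees, whose ends partition
$\Lambda_\rho$. By lemma~\ref{lem:tree}, the two convex hulls are at
distance at least $\lambda^{-1}L'-\lambda-2D$, which exceeds $w_0$ for
large $L$. The parts containing the end of the ray form a neighborhood
basis of that end.
\end{proof}

We return to the general case $n\geq1$. A \emph{collar system} is a
$\Gamma$-invariant, locally finite union $N\subset X$ of disjoint compact
submanifolds, called \emph{collars,} together with a $\Gamma$-invariant
metric on $N$, such that
\begin{enumerate}
\item each collar is isometric to the product of the unit $2$-sphere and a
compact interval,
\item no element of $\Gamma$ interchanges the two boundary spheres of a
collar, and
\item the closure of each component of $X-N$ is compact.
\end{enumerate}
These closures are the \emph{pieces} of $N$. We say that $N$ is
\emph{conformal} for a structure $c$ if its metric represents the
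restriction of~$c$.

\begin{proposition}
Every map $S^k\to\cK_\alpha$ is homotopic to a map $u\mapsto c_u$ for which
there are a finite open cover $\{U_j\}$ of $S^k$ and collar systems $N_j$
such that
\begin{enumerate}
\item $N_j$ is conformal for $c_u$ whenever $u\in U_j$, and
\item $N_j$ and $N_{j'}$ are disjoint whenever $j\neq j'$ and $U_j$ meets
$U_{j'}$.
\end{enumerate}
\label{prop:collars}
\end{proposition}

\begin{proof}
Lift the family to pairs $(\varphi_u,\rho_u)$. Suppose first that $n\geq2$,
and take $A$ to be the set of the $\rho_u$. By theorem~\ref{thm:flow} and
lemmas~\ref{lem:orbits}(1) and~\ref{lem:enough}, the $\rho_u$ can be
deformed in $\cR_\alpha$ until they all have enough necks.
Lemma~\ref{lem:holonomy} lifts this to a homotopy of the pairs. Put
$\epsilon=1$.

If $n=1$, no deformation is needed, and we define shells directly. Take the
line $\CH_{\rho_u}$ as the axis. If some element of $\Gamma$ interchanges
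the two ends of $\Gamma$, fix one such element and let $p_u$ be its fixed
point on the axis. Otherwise let $p_u=\pi(o)$. Take the points of the orbit
of $p_u$ as centers, and use the shells $S^2\times[-\epsilon,\epsilon]$,
with $\epsilon$ so small that they are disjoint for every $u$. They have
all the properties listed in lemma~\ref{lem:shells}.

In either case, choose disjoint nondegenerate compact intervals
$I_0,\ldots,I_k$ in $(0,\epsilon)$. For each $u$ and $i$, the preimage
under $\varphi_u$ of the sets $S^2\times I_i$ and $S^2\times(-I_i)$ in all
the shells is a collar system conformal for $c_u$. Condition (2) of the
definition holds because an element preserving a collar preserves the shell
containing it, and each half of that shell.

The shells at a parameter $u_0$ persist on a small closed ball $W$ about
$u_0$, with continuously varying axes and centers. This is clear for $n=1$.
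For $n\geq2$, regard the necks as partitions of $\partial\Gamma$, and use
(S1), the uniqueness of shortest segments, and the finiteness of the number
of orbits. New necks may appear on $W$, and we ignore them. Let
$N_{W,i}(u)$, for $u\in W$, be the union of the collars given by $\pm I_i$
in the persisting shells. Collars have finite stabilizers, so by the first
standard fact of section~\ref{sec:reductions} there are equivariant
isometries $N_{W,i}(u_0)\to N_{W,i}(u)$ depending continuously on $u$. By
isotopy extension, each $N_{W,i}(u)$ is a collar system.

Choose finitely many $W$ whose interiors cover $S^k$. At any one parameter,
two shells are equal or disjoint. So $N_{W,i}(u)$ and $N_{W',i'}(u)$ are
disjoint whenever $i\neq i'$ and $u\in W\cap W'$. By compactness there is
an $\eta>0$ such that they are always more than $4\eta$ apart, in a fixed
invariant metric on~$X$.

It remains to make the systems locally constant. Given $u_1\in S^k$, choose
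one of the $W$ containing it in its interior. On a small open ball
$U\subset W$ about $u_1$, there are for each $i$ equivariant isotopies of
$X$, starting at the identity and continuous in $u\in U$, that carry
$N_{W,i}(u_1)$ with its metric to $N_{W,i}(u)$. We may assume that they are
supported within $2\eta$ of $N_{W,i}(u)$.

Triangulate $S^k$ so finely that each open vertex star $U_j'$ of the
barycentric subdivision lies in one of the balls $U$. Let $i(j)$ be the
dimension of the simplex whose barycenter is that vertex. Put
$N_j=N_{W,i(j)}(u_1)$, using the $W$ and $u_1$ belonging to $U$. Distinct
stars that meet have different values of $i(j)$. So their systems are
disjoint, and at a common parameter their isotopies have disjoint supports.
Choose an open cover $\{U_j\}$ with $\overline{U_j}\subset U_j'$, and
continuous functions $\beta_j\colon S^k\to[0,1]$ supported in $U_j'$ and
equal to $1$ on $U_j$. At each $u$, run the $j$-th isotopy up to time
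$\beta_j(u)$, for all $j$ at once, and pull back $c_u$. This is the
required homotopy.
\end{proof}

\section{Structures that are standard on a collar system}
\label{sec:standard}

Fix a smooth function $\beta\geq0$ on $[0,1]$ that is symmetric about
$1/2$, vanishes near the endpoints, and has integral $1$. For $\tau\geq0$,
the metric
\[ h_\tau=g_{S^2}+\bigl(1+(\tau/l)\,\beta(t/l)\bigr)^2dt^2 \]
on a collar $S^2\times[0,l]$ is a product of length $l+\tau$ that agrees
with the original metric near the boundary. For a collar system $N$, let
$\cC(N)$ be the space of structures on $\cO$ represented on each collar by
some $h_\tau$, where $\tau$ may depend on the orbit of the collar. Put
$\cK(N)=\cC(N)\cap\cK_\alpha$. The union of two disjoint collar systems $N$
and $N'$ is a collar system, and $\cK(N\cup N')=\cK(N)\cap\cK(N')$.

\begin{proposition}
For every collar system $N$, the space $\cK(N)$ is nonempty and weakly
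contractible.
\label{prop:standard}
\end{proposition}

The proof takes two lemmas. Since $X$ is simply connected, so are the
pieces, and the graph dual to $N$ is a locally finite tree on which
$\Gamma$ acts properly and cocompactly.

\begin{lemma}
The space $\cC(N)$ is nonempty and weakly contractible.
\label{lem:pieces}
\end{lemma}

\begin{proof}
Decreasing every $\tau$ to $0$ retracts $\cC(N)$ onto the space $\cC_0(N)$
of structures for which $N$ is conformal. Let $P$ be a piece, and $\Phi$
its finite stabilizer. Identify each adjacent collar conformally with the
region $e^{-l}\leq|z|\leq1$ of its own copy of the unit ball in $\R^3$, so
that the boundary sphere lying in $P$ goes isometrically to $|z|=1$.
Filling in the balls gives a closed simply connected manifold
$\widehat P=P\cup B$, where $B$ is the union of the unit balls. The action
of $\Phi$ extends to $\widehat P$ by orthogonal maps between the balls. If
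$\cO$ is a manifold, this action is free, since a nontrivial element
preserving a ball would fix a point of its boundary.

The space $\cC_0(N)$ is the product, over representatives $P$ of the
finitely many orbits of pieces, of the spaces $\cC(\widehat P,B)$ of
$\Phi$-invariant structures on $\widehat P$ that are Euclidean on $B$. By
the Poincar\'e Conjecture and the linearization of smooth finite group
actions on $S^3$ \cite{DL}, we may identify $\widehat P$ with $S^3$ so that
$\Phi\subset\SO(4)$. In the bundle of lemma~\ref{lem:finite}, the preimage
of $\cC(\widehat P,B)$ is the set of $\varphi\in\Diff_\Phi(S^3)$ whose
restriction to $B$ is conformal from the Euclidean to the round structure.
It suffices to show that the inclusion of this set into $\Diff_\Phi(S^3)$
is a weak equivalence. Restriction to $B$ is a fibration from
$\Diff_\Phi(S^3)$ to the space $\mathcal E$ of equivariant embeddings
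$B\to S^3$. So it suffices to show that the inclusion of the conformal
embeddings into $\mathcal E$ is a weak equivalence.

Take a compact family in $\mathcal E$. First precompose it, on each ball,
with dilations whose factor decreases from $1$ to a small $\epsilon$. If an
embedding takes the center of a ball to $p$, use stereographic projection
from $-p$ to regard it on that ball as a map $e$ to $T_pS^3$ with $e(0)=0$.
Deform $e$ to its derivative through the maps $z\mapsto e(tz)/t$. Finally,
write the derivative in polar form $US$, and move the positive symmetric
matrix $S$ linearly to $\frac13(\operatorname{tr}S)I$. In the last two
stages, the image of the ball stays within $O(\epsilon)$ of $p$, so
different balls remain disjoint. All three stages preserve equivariance and
keep conformal embeddings conformal, and at the end every embedding is
conformal.
\end{proof}

For $c\in\cC(N)$ and $\sigma\geq0$, let $c^\sigma\in\cC(N)$ be obtained by
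replacing $h_\tau$ with $h_{\tau+\sigma}$ on every collar.

\begin{lemma}
Every $c\in\cC(N)$ is Kleinian. Moreover, for $\sigma>0$ we have
$\delta(c^\sigma)\leq\delta(c)$ and $\delta(c^\sigma)\leq C_N/\sigma$,
where $C_N$ depends only on~$N$.
\label{lem:stretch}
\end{lemma}

\begin{proof}
Cut $X$ into blocks along the middle spheres of the collars. Each block can
be capped off conformally as above, and the result is conformally $S^3$
\cite{Kui}. So $\varphi$ embeds each block as the complement of finitely
many open round balls with disjoint closures. Adjacent blocks go to
opposite sides of their common sphere. Since the dual graph is a tree,
$\varphi$ is injective.

The hyperplanes spanned by the boundary spheres of a block bound a convex
region of $\HH$. As there are finitely many orbits of blocks, distinct
hyperplanes of a region are at distance at least some $\epsilon>0$. So the
regions tile $\HH$, in the pattern of the dual tree. Take $x$ in the
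interior of a region, and let $k(\gamma)$ be the distance that $\gamma$
moves the corresponding vertex of the tree. Then
$d(x,\rho(\gamma)x)\geq\epsilon(k(\gamma)-1)$, so $\rho$ is convex
cocompact. The action on $\varphi(X)$ is proper and cocompact, so
$\varphi(X)$ is an open and closed subset of $\Omega_\rho$. The limit set
is totally disconnected, so $\Omega_\rho$ is connected, and $c$ is
Kleinian.

Each collar determines an axis in $\HH$, perpendicular to its hyperplane.
The tiling for $c^\sigma$ is obtained from the one for $c$ by inserting, at
each hyperplane, the slab between two hyperplanes perpendicular to the axis
and at distance $\sigma$ from each other. The slab is
$\mathbb H^3\times[0,\sigma]$ with the metric
$g_{\mathbb H^3}+\cosh^2\!y\;dt^2$, where $y$ is distance to the axis.
Projecting each slab to $\mathbb H^3$ gives a $1$-Lipschitz map that
intertwines the holonomy of $c^\sigma$ with that of $c$. Hence
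$\delta(c^\sigma)\leq\delta(c)$.

For $c^\sigma$, the segment from $x$ to its image under $\gamma$ crosses
$k(\gamma)$ slabs, so it has length at least $\sigma k(\gamma)$. The number
of $\gamma$ with $k(\gamma)\leq j$ is at most $e^{C_N(j+1)}$, where $C_N$
depends only on the action on the tree. This gives the last inequality.
\end{proof}

\begin{proof}[Proof of proposition~\ref{prop:standard}]
Fix $\sigma>C_N/\alpha$. By lemma~\ref{lem:stretch}, $c\mapsto c^\sigma$
maps $\cC(N)$ into $\cK(N)$, and the homotopy $c^{t\sigma}$,
$0\leq t\leq1$, keeps $\cK(N)$ within itself. So the inclusion
$\cK(N)\to\cC(N)$ is a homotopy equivalence, and lemma~\ref{lem:pieces}
applies.
\end{proof}

\section{The complex of collar systems}
\label{sec:complex}

Let $\cS$ be the simplicial complex whose vertices are the collar systems,
not taken up to isotopy, and whose simplices are the finite sets of
pairwise disjoint systems. It is nonempty by
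proposition~\ref{prop:collars}.

\begin{proposition}
The complex $\cS$ is contractible.
\label{prop:complex}
\end{proposition}

\begin{proof}
Let $N_1,\ldots,N_p$ be the vertices of a finite subcomplex. We will deform
its inclusion into a cone. A \emph{move} replaces one $N_i$ by a system
that is disjoint from $N_i$, and from each $N_j$ disjoint from $N_i$. It
changes the simplicial map to a contiguous one, so preserves its homotopy
class.

Take any collar system $N_0$. Since no element of $\Gamma$ interchanges the
ends of a collar, the interval coordinates define an invariant function
$N_0\to[0,1]$. By Sard's theorem, some interior level $\Sigma$ of this
function is transverse to all the $\partial N_i$. Call a collar system
\emph{thin} if each of its collars meets $\Sigma$ in a union of annuli of
the form (circle)$\,\times\,$(interval), transverse to the boundary.

Let $S$ be an invariant, locally finite union of disjoint spheres that is
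invariantly cooriented, is transverse to $\Sigma$, and has relatively
compact complementary components. Then any invariant neighborhood of $S$
contains a thin collar system. Indeed, thicken $S$ along an invariant
vector field transverse to $S$ and tangent to $\Sigma$, and use the fact
that a smooth finite group action on $S^2$ preserves a round metric.

Choose invariantly one boundary sphere of each collar of $N_i$, push these
spheres slightly outside $N_i$, and thicken them. This is a move, so we may
assume that all the $N_i$ are thin.

Suppose that some of them meet $\Sigma$. Among the disks in $\Sigma$
bounded by circles of $\Sigma\cap\partial N_j$, for all $j$, choose one,
$D_0$, that is minimal under inclusion. Say
$\partial D_0\subset\partial N_i$. By thinness and minimality, the interior
of $D_0$ misses $N_i$, and $D_0$ misses every $N_j$ disjoint from $N_i$. In
particular, $D_0$ is the closure of a component of $\Sigma-N_i$, and any
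two of its translates are equal or disjoint.

Again choose one boundary sphere of each collar of $N_i$ invariantly, now
including the one that contains $\partial D_0$. Push these spheres slightly
outside $N_i$, and compress them equivariantly along the translates of
$D_0$. The new spheres inherit an invariant coorientation. Their
complementary components are obtained from the previous ones by cutting
along disks and attaching finitely many $2$-handles, so are relatively
compact. Thickening the new spheres gives a move that replaces $N_i$ by a
thin system meeting $\Sigma$ in fewer orbits of annuli.

After finitely many moves, every $N_i$ misses $\Sigma$. The image of the
subcomplex then lies in the star of a small thickening of $\Sigma$.
\end{proof}

\section{Contracting the family}
\label{sec:end}

\begin{proof}[Proof of Theorem B]
By section~\ref{sec:reductions}, it remains to show that a map
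$c\colon S^k\to\cK_\alpha$ is null-homotopic, when $\Gamma$ is infinite. We
may assume that $c$ is as in proposition~\ref{prop:collars}.

For a simplex $J$ of $\cS$, let $\cK(J)=\bigcap_{N\in J}\cK(N)$. By
proposition~\ref{prop:standard}, applied to the union of the systems in
$J$, it is nonempty and weakly contractible. Also $\cK(J')\subset\cK(J)$
when $J\subset J'$. By induction over the skeleta of the barycentric
subdivision, we can therefore construct a map
$\Theta\colon|\cS|\to\cK_\alpha$ that takes each simplex
$J_0\subset\cdots\subset J_p$ of the subdivision into $\cK(J_0)$.

Triangulate $S^k$ so that each closed simplex lies in some $U_j$. For a
simplex $\Delta$, put $J(\Delta)=\{N_j\mid\Delta\subset U_j\}$. By
proposition~\ref{prop:collars}, this is a simplex of $\cS$, and
$c(\Delta)\subset\cK(J(\Delta))$. The assignment $\Delta\mapsto J(\Delta)$
reverses inclusions, so it defines a simplicial map $g\colon S^k\to|\cS|$
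of barycentric subdivisions. By construction,
$\Theta g(\Delta)\subset\cK(J(\Delta))$ as well.

The spaces $\cK(J(\Delta))$ are weakly contractible and increase with
$\Delta$. So a homotopy from $c$ to $\Theta g$ can be built one simplex at
a time. By proposition~\ref{prop:complex}, $g$ is null-homotopic, and hence
so is~$c$.
\end{proof}

As shown in section~\ref{sec:reductions}, Theorem~A and the corollary
follow.

\begin{thebibliography}{99}

\bibitem{AA} R. Aiyama and K. Akutagawa, \emph{$3$-manifolds with positive
flat conformal structure}, Proc. Amer. Math. Soc. \textbf{140} (2012),
3587--3592.

\bibitem{BK1} R. Bamler and B. Kleiner, \emph{Ricci flow and diffeomorphism
groups of $3$-manifolds}, J. Amer. Math. Soc. \textbf{36} (2023), 563--589.

\bibitem{BK2} R. Bamler and B. Kleiner, \emph{Ricci flow and
contractibility of spaces of metrics}, arXiv:1909.08710.

\bibitem{BBS} R. Boyd, C. Bregman and J. Steinebrunner, \emph{Moduli spaces
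of $3$-manifolds with boundary are finite}, preprint, 2024.

\bibitem{ChL} O. Chodosh and C. Li, \emph{Generalized soap bubbles and the
topology of manifolds with positive scalar curvature}, Ann. of Math.
\textbf{199} (2024), 707--740; arXiv:2008.11888.

\bibitem{CL} T.-K. A. Chow and Y. Li, \emph{Equivariant $3$-manifolds with
positive scalar curvature}, arXiv:2109.12725.

\bibitem{CDP} M. Coornaert, T. Delzant and A. Papadopoulos,
\emph{G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Math. 1441,
Springer, 1990.

\bibitem{DGK1} J. Danciger, F. Gu\'eritaud and F. Kassel, \emph{Geometry
and topology of complete Lorentz spacetimes of constant curvature}, Ann.
Sci. \'Ec. Norm. Sup\'er. \textbf{49} (2016), 1--56.

\bibitem{DGK2} J. Danciger, F. Gu\'eritaud and F. Kassel, \emph{Margulis
spacetimes via the arc complex}, Invent. Math. \textbf{204} (2016),
133--193.

\bibitem{Deng} J. Deng, \emph{Locally conformally flat manifolds with
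positive scalar curvature: Kleinian groups, moduli spaces, and Euclidean
rigidity}, arXiv:2609.02267.

\bibitem{dR} G. de Rham, \emph{Reidemeister's torsion invariant and
rotations of $S^n$}, Differential Analysis (Bombay Colloq.), Oxford Univ.
Press, 1964, 27--36.

\bibitem{DL} J. Dinkelbach and B. Leeb, \emph{Equivariant Ricci flow with
surgery and applications to finite group actions on geometric
$3$-manifolds}, Geom. Topol. \textbf{13} (2009), 1129--1173.

\bibitem{GH} \'E. Ghys and P. de la Harpe (eds.), \emph{Sur les groupes
hyperboliques d'apr\`es Mikhael Gromov}, Progr. Math. 83, Birkh\"auser,
1990.

\bibitem{GW} O. Guichard and A. Wienhard, \emph{Anosov representations:
domains of discontinuity and applications}, Invent. Math. \textbf{190}
(2012), 357--438.

\bibitem{H1} A. Hatcher, \emph{A proof of the Smale conjecture,
$\Diff(S^3)\simeq\Or(4)$}, Ann. of Math. \textbf{117} (1983), 553--607.

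\bibitem{H2} A. Hatcher, \emph{Homological stability for automorphism
groups of free groups}, Comment. Math. Helv. \textbf{70} (1995), 39--62.

\bibitem{HMR} S. Hong, D. McCullough and J. H. Rubinstein, \emph{The Smale
Conjecture for lens spaces}, arXiv:math/0411016.

\bibitem{Hou} Y. Hou, \emph{Higher dimensional Kleinian groups of small
Hausdorff dimension are classical Schottky groups II}, arXiv:2611.03335.

\bibitem{Iz} H. Izeki, \emph{Convex-cocompactness of Kleinian groups and
conformally flat manifolds with positive scalar curvature}, Proc. Amer.
Math. Soc. \textbf{130} (2002), 3731--3740.

\bibitem{Kui} N. Kuiper, \emph{On conformally-flat spaces in the large},
Ann. of Math. \textbf{50} (1949), 916--924.

\bibitem{Kul} R. Kulkarni, \emph{On the principle of uniformization}, J.
Differential Geom. \textbf{13} (1978), 109--138.

\bibitem{Na} S. Nayatani, \emph{Patterson--Sullivan measure and conformally
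flat metrics}, Math. Z. \textbf{225} (1997), 115--131.

\bibitem{P1} R. Palais, \emph{Local triviality of the restriction map for
embeddings}, Comment. Math. Helv. \textbf{34} (1960), 305--312.

\bibitem{P2} R. Palais, \emph{Homotopy theory of infinite dimensional
manifolds}, Topology \textbf{5} (1966), 1--16.

\bibitem{SY} R. Schoen and S.-T. Yau, \emph{Conformally flat manifolds,
Kleinian groups and scalar curvature}, Invent. Math. \textbf{92} (1988),
47--71.

\bibitem{So} J. Souto, \emph{The rank of the fundamental group of certain
hyperbolic $3$-manifolds fibering over the circle}, Geom. Topol. Monogr.
\textbf{14} (2008), 505--518.

\bibitem{Su1} D. Sullivan, \emph{The density at infinity of a discrete
group of hyperbolic motions}, Publ. Math. IH\'ES \textbf{50} (1979),
171--202.

\bibitem{Su2} D. Sullivan, \emph{Quasiconformal homeomorphisms and dynamics
II}, Acta Math. \textbf{155} (1985), 243--260.

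\bibitem{Th} W. Thurston, \emph{Minimal stretch maps between hyperbolic
surfaces}, arXiv:math/9801039.

\bibitem{Wh} M. White, \emph{Injectivity radius and fundamental groups of
hyperbolic $3$-manifolds}, Comm. Anal. Geom. \textbf{10} (2002), 377--395.

\end{thebibliography}

\end{document}
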